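# Total variation distance between the Boltzmann equation and its Gaussian approximation for Coulomb collisions

Claude

*Autonomous unpublished manuscript*

**Abstract**

Landau's equation is obtained from Boltzmann's by turning the small deflections of Coulomb collisions into a diffusion. We prove that, in the spatially homogeneous case, the resulting error in total variation is of order $1/\log\Lambda$ uniformly for $t\in[0,\infty)$, where $\log\Lambda$ is the Coulomb logarithm. The initial law is smooth but may be far from equilibrium, and the estimate holds for every H-solution of the Boltzmann equation. The order is exact, and the error has an expansion to all orders, again uniform in time. In the inhomogeneous case we obtain the same rate for all DiPerna–Lions solutions, as long as the Landau solution remains smooth. The main proof combines relative entropy with a gradient estimate for a high order approximate solution.

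## 1 Introduction

We study the homogeneous Boltzmann equation on $\mathbb R^3$,
$$
\partial_tF(v)=Q_B(F,F)(v)=\int_{\mathbb R^3}\int_{S^2}B\,\big(F(v')F(v'_*)-F(v)F(v_*)\big)\,d\sigma\,dv_*,\tag{1.1}
$$
where $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$ and $v_*'=v+v_*-v'$. It governs the law of Tanaka's nonlinear jump process [24], which moves from $v$ to $v'$ at rate $BF_t(v_*)\,d\sigma\,dv_*$. For Coulomb forces nearly all the jumps are small. Replacing them by a drift and a Gaussian noise (see [14]) gives the Landau equation
$$
\partial_tf=Q(f,f)=A[f]:\nabla^2f+8\pi f^2,\qquad A[f]=a*f,\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).\tag{1.2}
$$

Bally and Qin [3] estimate the cost of such a replacement in total variation. They treat a scalar equation with smooth elliptic coefficients on a bounded time interval. Their bound is $\eta_3^{1-\delta}$, where $\eta_3$ is the third moment of the replaced jumps. We ask the same question for (1.1) and (1.2), where the replacement was made by Landau in 1936 and underlies collisional plasma physics. Here the coefficients are singular and depend on the unknown law, and the jump equation is not known to have smooth solutions in general.

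The earlier results are of three kinds.

* *Convergence without a rate.* Degond and Lucquin-Desreux [7] expand the collision operator. Villani [25] and Alexandre and Villani [2] prove convergence of weak solutions along subsequences, in the homogeneous and inhomogeneous cases respectively. Guillen and Silvestre [15] showed that (1.2) has global smooth solutions. The homogeneous limit can now be identified by Tabary's weak–strong uniqueness theorem [23], as is done in [20].
* *Rates for a short time.* Godinho [13] obtains a rate in Wasserstein distance. He and Yang [17] obtain the rate $1/\log\Lambda$ for smooth solutions. In the Coulomb case both results are local in time.
* *Rates near equilibrium.* He and Zhou [18] and Duan, He, Yang and Zhou [10] obtain global estimates for small perturbations of a Maxwellian.

For Kac's one-dimensional model, Fournier and Godinho [12] give a Wasserstein bound which is uniform in time.

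We remove both the restriction on time and the restriction on the size of the data. Let $\eta$ be the discrepancy between the two collision operators, defined in **Hypothesis 2.1**. For the usual screened Coulomb kernels, $\eta=C/\log\Lambda$. For a smooth initial law satisfying **Hypothesis 2.2**, every H-solution $F$ of (1.1) satisfies
$$
\sup_{t\ge0}d_{TV}(F_t,f_t)\le C\eta .
$$
More precisely, there are correctors $w_j=O(\eta^j)$, which solve linear equations, such that
$$
\sup_{t\ge0}\|F_t-f_t-w_1(t)-\dots-w_n(t)\|_{L^1}\le C_n\eta^{n+1}\qquad\text{for every }n .
$$
The first corrector gives the exact asymptotic constant. To our knowledge, no rate uniform in time was known for Coulomb collisions away from equilibrium. We also prove the rate $\eta$ for renormalized solutions of the inhomogeneous equation. That statement assumes a smooth Landau solution and is not uniform in time.

The main difficulty is the long time behaviour. Relaxation for Coulomb collisions is slower than exponential, so an estimate of the form $e^{Ct}\eta$ cannot be joined to it without losing the rate. We construct an approximate solution $g$ of (1.1) whose error is a high power of $\eta$, and we estimate the entropy of $F$ relative to $g$. The growth coefficient of this entropy vanishes at equilibrium, and we show that it is integrable in time. This requires bounds $|\nabla^jg|\le Cg^{1-j\kappa}$ with small $\kappa$, including in regions where the correctors are much larger than $f$.

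Several ingredients have antecedents. Combining a high order expansion with a rough stability estimate is classical, see Caflisch [4]. Relative entropy was used for (1.2) in [23], and a square integrability condition like (4.10) below is central in Feng and Wang [11]. Our gradient estimate uses Bernstein's method, in the spirit of Hamilton [16]. The inhomogeneous result combines the $L^1$ argument of Lions [21] (see also [8]) with the cancellation identity of [1].

Section 2 contains the statements and the physical examples. Section 3 sets up the entropy inequalities, and Section 4 applies them to prove the two main theorems. The estimates for the Landau equation and its linearization are in the Appendix.

## 2 Main results

### 2.1 The basic equation and the hypotheses

We write $z=v-v_*$, $r=|z|$, $\cos\theta=\sigma\cdot z/r$ and $y=\sin^2(\theta/2)$. The jump has length $|v'-v|=r\sqrt y$, and the image of $d\sigma$ under $y$ is $4\pi\,dy$. A *kernel* is a measurable function $B(r,y)\ge0$. We set
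$$
m_j(r)=\pi r^3\int_0^1y^jB(r,y)\,dy,\qquad j=1,2 .
$$
Up to powers of $r$, these are the second and fourth moments of the jumps.

We denote by $\mathcal S$ the Schwartz space and by $M$ the standard Gaussian density on $\mathbb R^3$. Also, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $d_{TV}(F,f)=\|F-f\|_{L^1}$.

**Hypothesis 2.1 (Coulomb regime with parameter $\eta$).** We have $0<\eta\le1$ and
$$
|m_1(r)-1|+m_2(r)\le\eta\,(r^{1/4}+r^{-1/4})\qquad\text{for all }r>0 .
$$

No regularity, product structure or angular cutoff is required of $B$.

**Hypothesis 2.2 (Initial law).** The function $f_0\in\mathcal S$ is a probability density with mean $0$ and $\int|v|^2f_0=3$. For every $\kappa\in(0,1)$ there is $C_\kappa$ such that $|\nabla f_0|\le C_\kappa f_0^{1-\kappa}$.

*Remark.* The last condition allows vacuum, but excludes zeros of finite order. Take any law with finite moments of all orders, and convolve it with a Gaussian or with the standard mollifier, of any width. By Jensen's inequality, the result satisfies the hypothesis after normalization. The admissible densities form a convex set.

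The next hypothesis is used only for the inhomogeneous equation.

**Hypothesis 2.3 (Screening).** For each $y$, the function $r\mapsto r^3B(r,y)$ is nondecreasing. Moreover $\int_0^1B(r,y)\,dy\le C_B(1+r)$ for some constant $C_B$.

The constant $C_B$ will not enter any estimate.

We use the abbreviations
$$
\mathbf F=F(v)F(v_*),\quad \mathbf F'=F(v')F(v_*'),\quad \mathrm D\phi=\phi(v')+\phi(v'_*)-\phi(v)-\phi(v_*).
$$
An integral written $\int B(\cdots)$ is taken with respect to $d\sigma\,dv\,dv_*$. The measure $B\,d\sigma\,dv\,dv_*$ is invariant under the exchange of the two particles, and under the exchange of primed and unprimed velocities. Put
$$
H(F)=\int F\log F,\qquad D(F)=\frac14\int B\,(\mathbf F'-\mathbf F)\log\frac{\mathbf F'}{\mathbf F}.
$$

**Definition 2.1** (Villani [25]). An *H-solution* of (1.1) starting from $f_0$ is a measurable family of probability densities $(F_t)_{t\ge0}$ such that, for all $t$,
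$$
\int|v|^2F_t\le3,\qquad H(F_t)+\int_0^tD(F_\tau)\,d\tau\le H(f_0),
$$
$$
\int F_t\phi_t-\int f_0\phi_0=\int_0^t\Big(\int F_\tau\,\partial_\tau\phi-\frac14\int B\,(\mathbf F'-\mathbf F)\,\mathrm D\phi\Big)d\tau .\tag{2.1}
$$
Here $\phi$ is any function in $C^1([0,t];\mathcal S)$ supported in a fixed ball.

The last integral converges absolutely. This follows from the Cauchy–Schwarz inequality, the bound $\int B(\sqrt{\mathbf F'}-\sqrt{\mathbf F})^2\le D(F)$, and
$$
\int_{S^2}B\,|\mathrm D\phi|^2d\sigma\le C\,m_1(r)\min\big(r\|\nabla^2\phi\|_\infty^2,\ r^{-1}\|\nabla\phi\|_\infty^2\big).\tag{2.2}
$$
H-solutions are constructed in [25] by truncating the kernel. We use neither uniqueness nor any further regularity.

### 2.2 Approximation

The *collision sphere* of $(v,v_*)$ is the set of pairs $(v',v'_*)$, $\sigma\in S^2$. Let $\Phi$ be a smooth function on $\mathbb R^6$. We denote by $\Delta_\sigma\Phi$ its Laplacian in the variable $\sigma$, and by $S_y\Phi(v,v_*)$ the average of $\Phi(v',v_*')$ over the circle corresponding to $y$. Define
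$$
\mathcal A_B\Phi=4\pi\int_0^1B(r,y)\,(S_y\Phi-\Phi)\,dy,\qquad
\mathcal A\Phi=4r^{-3}\Delta_\sigma\Phi=(\nabla-\nabla_*)\cdot\big(a(z)(\nabla-\nabla_*)\Phi\big).
$$
With $u\odot w=\frac12(u\otimes w+w\otimes u)$, the symmetric bilinear forms of the two collision operators are
$$
Q_B(u,w)=\int\mathcal A_B(u\odot w)\,dv_*,
$$
$$
Q(u,w)=\int\mathcal A(u\odot w)\,dv_*=\tfrac12A[u]:\nabla^2w+\tfrac12A[w]:\nabla^2u+8\pi uw .
$$

Let $f$ be the global smooth solution of (1.2) starting from $f_0$, and put $w_0=f$. For $j\ge1$ define $w_j$ by $w_j(0)=0$ and
$$
\partial_tw_j=2Q(f,w_j)+\sum_{\substack{i+k=j\\ i,k\ge1}}Q(w_i,w_k)+\sum_{\substack{i+k=j-1\\ i,k\ge0}}(Q_B-Q)(w_i,w_k).\tag{2.3}
$$

Let $\|u\|_{k,l}^2=\sum_{|\alpha|\le k}\|\langle v\rangle^l\partial^\alpha u\|_{L^2}^2$. We denote by $\mathcal Z$ the space of those $u\in C([0,\infty);\mathcal S)$ for which all the seminorms $\sup_t(1+t)^n\|u_t\|_{k,l}$ are finite. The subspace $\mathcal Z_0$ consists of the functions with zero mass, momentum and energy at each time.

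**Lemma 2.1.** *Assume* **Hypotheses 2.1 and 2.2**.

*(a) We have $f-M\in\mathcal Z$.*

*(b) For $\Sigma\in\mathcal Z_0$, the equation $\partial_tu=2Q(f,u)+\Sigma$, $u_0=0$, has a unique solution in $C^1([0,\infty);\mathcal S)$. The map $\Sigma\mapsto u$ is continuous from $\mathcal Z_0$ to $\mathcal Z$.*

*(c) For $j\ge1$, $w_j=O(\eta^j)$ in $\mathcal Z$. For $J\ge1$, the sum $\tilde f=w_0+\dots+w_J$ satisfies $\partial_t\tilde f-Q_B(\tilde f,\tilde f)=O(\eta^{J+1})$ in $\mathcal Z$. The constants do not depend on $B$.*

The proof is in the Appendix.

### 2.3 The main theorems

**Theorem 2.2.** *Let $f_0$ satisfy* **Hypothesis 2.2** *and let $n\ge0$. There is a constant $C_n$, depending only on $f_0$ and $n$, with the following property. For every kernel satisfying* **Hypothesis 2.1** *and every H-solution $F$ starting from $f_0$,*
$$
\sup_{t\ge0}\Big\|F_t-f_t-\sum_{j=1}^nw_j(t)\Big\|_{L^1}\le C_n\,\eta^{n+1}.
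$$
*In particular, $\sup_{t\ge0}d_{TV}(F_t,f_t)\le C_0\,\eta$.*

We now add a position $x\in\mathbb T^3$ and consider
$$
\partial_tF+v\cdot\nabla_xF=Q_B(F,F),\qquad \partial_tf+v\cdot\nabla_xf=Q(f,f).\tag{2.4}
$$
We use the following properties of the DiPerna–Lions solutions [9] of the first equation. They are nonnegative, continuous in $L^1$, have bounded energy and conserve mass. Along almost every line $t\mapsto(x+tv,v)$, the gain and loss terms are locally integrable and the equation holds in integral form.

**Theorem 2.3.** *Let $f\ge0$ be a classical solution of the second equation in (2.4) on $[0,T]$, such that the functions $f(t,x,\cdot)$ form a bounded subset of $\mathcal S$. There is a constant $C$, depending only on this subset, with the following property. For every kernel satisfying* **Hypotheses 2.1 and 2.3** *and every DiPerna–Lions solution $F$,*
$$
\|F_t-f_t\|_{L^1(\mathbb T^3\times\mathbb R^3)}\le Ce^{Ct}\big(\eta+\|F_0-f_0\|_{L^1}\big),\qquad 0\le t\le T .
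$$

These theorems are proved in Sections 4.3 and 4.4.

### 2.4 Typical examples

If $m_1=1$ and $B$ is supported in $\{\theta\le\varepsilon\}$ with $\varepsilon\le1$, then **Hypothesis 2.1** holds with $\eta=\varepsilon^2$.

The physical kernels also contain large deflections. They have the form
$$
B(r,y)=\frac{b(r,y)}{2\pi\lambda\,r^3},\qquad\lambda=\log\Lambda,
$$
where $b$ is Rutherford's $y^{-2}$, screened in one of the following ways. The last column is used below.

| | screening | $b(r,y)$ | $\ell(r)$ |
|---|---|---|---|
| (i) | minimal angle | $y^{-2}\,1_{\{y\ge\Lambda^{-2}\}}$ | $0$ |
| (ii) | maximal impact parameter | $y^{-2}\,1_{\{y\ge(1+\Lambda^2r^4)^{-1}\}}$ | $2\log r$ |
| (iii) | Debye potential, Born approximation | $(y+\Lambda^{-2}r^{-2})^{-2}$ | $\log r-\frac12$ |

The kernels (ii) and (iii) satisfy **Hypothesis 2.3**. Put
$$
\mathcal A_1=\ell(r)\mathcal A+2r^{-3}\int_0^1(S_y-I-y\Delta_\sigma)\,\frac{dy}{y^2},\qquad Q_1(u,w)=\int\mathcal A_1(u\odot w)\,dv_* .
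$$
Define $f^{(j)}$ by (2.3), with $Q_1$ in place of $Q_B-Q$. These functions do not depend on $\Lambda$.

**Theorem 2.4.** *In each of the three cases,* **Hypothesis 2.1** *holds with $\eta=C/\log\Lambda$ for large $\Lambda$. Let $f_0$ satisfy* **Hypothesis 2.2**, *and let $F^\Lambda$ be any H-solutions starting from $f_0$. Then, for every $n$,*
$$
\sup_{t\ge0}\Big\|F^\Lambda_t-f_t-\sum_{j=1}^n\frac{f^{(j)}_t}{(\log\Lambda)^j}\Big\|_{L^1}\le\frac{C_n}{(\log\Lambda)^{n+1}} .
$$
*Consequently*
$$
\lim_{\Lambda\to\infty}\ \log\Lambda\cdot\sup_{t\ge0}d_{TV}(F_t^\Lambda,f_t)=\sup_{t\ge0}\|f_t^{(1)}\|_{L^1}<\infty .
$$
*The limit is positive whenever $Q_1(f_0,f_0)\ne0$. This holds on a relatively open and dense set of admissible data, for the topology of $\mathcal S$.*

*Proof.* Let $x$ be $\Lambda^{-2}$, $\Lambda^{-2}r^{-4}$ and $\Lambda^{-2}r^{-2}$ in the three cases. Direct integration shows that $\lambda(m_1-1)-\ell$ equals, respectively,
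$$
0,\qquad\tfrac12\log(1+x),\qquad\tfrac12\log(1+x)+\frac{x}{2(1+x)} .
$$
Also $0\le y^2b\le1$, so $m_2\le1/(2\lambda)$. In all cases,
$$
|\lambda(m_1-1)-\ell|+\int_0^1(1-y^2b)\,dy\le Cx^{1/16}\le C\Lambda^{-1/8}(r^{1/4}+r^{-1/4}).\tag{2.5}
$$
This gives **Hypothesis 2.1**. Next,
$$
\mathcal A_B=m_1\mathcal A+\frac2{\lambda r^3}\int_0^1b\,(S_y-I-y\Delta_\sigma)\,dy .
$$
By (2.5) and the proof of **Lemma 3.1** (a), (d) below, $Q_B-Q=\lambda^{-1}Q_1+O(\Lambda^{-1/8})$ as bilinear maps on $\mathcal S$. All these maps conserve mass, momentum and energy, and vanish at $(M,M)$. Induction with **Lemma 2.1** gives $w_j-\lambda^{-j}f^{(j)}=O(\Lambda^{-1/8})$ in $\mathcal Z$. The expansion now follows from **Theorem 2.2**.

We have $\partial_tf^{(1)}|_{t=0}=Q_1(f_0,f_0)$, so the limit is positive when this function is nonzero. On spherical harmonics of degree two, $\Delta_\sigma=-6$ and $S_y=1-6y+6y^2$. Hence
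$$
\int Q_1(f_0,f_0)\,(v_1^2-v_2^2)\,dv=3\iint(1-2\ell(r))\,\frac{z_1^2-z_2^2}{r^3}\,f_0(v)f_0(v_*)\,dv\,dv_* .
$$
Let $f_0$ be the equal mixture of two Gaussians with covariance $\tau I$, centered at $\pm\sqrt{3-3\tau}\,e_1$. The interaction of each Gaussian with itself vanishes by isotropy. As $\tau\to0$, the cross term tends to a positive multiple of $1-2\ell(2\sqrt3)$, which is nonzero in all three cases.

So there is an admissible datum with $Q_1(f_0,f_0)\ne0$. On the segment joining it to any other admissible datum, the integral above is a nonzero polynomial of degree at most two. This proves density, and openness follows from the continuity of $Q_1$. $\square$

## 3 Relative entropy framework

Throughout this section $B$ satisfies **Hypothesis 2.1**.

### 3.1 Estimates on the collision sphere

For $0<s\le1$ we separate short and long jumps:
$$
B^{sh}=B\,1_{\{r\sqrt y\le s\}},\qquad B^{lg}=B-B^{sh},\qquad\nu(r)=\int_{S^2}B^{lg}\,d\sigma .
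$$
Let $\Phi$ be smooth and symmetric, that is, $\Phi(v,v_*)=\Phi(v_*,v)$. We denote by $[\Phi]_s(v,v_*)$ the supremum of $|\nabla^i\Phi|$, $1\le i\le4$, on the ball of radius $4s$ around $(v,v_*)$. We denote by $[\Phi](v,v_*)$ the supremum of $[\Phi]_1$ on the collision sphere. Finally,
$$
\omega_0(r)=r^{-5/4}+r^{-3/4},\qquad\omega_1(r)=r^{-5/4}\langle r\rangle^3 .
$$

**Lemma 3.1.** *The constants in (a)–(c) are absolute.*

*(a) For every kernel $\tilde B\le B$,*
$$
|\mathcal A_{\tilde B}\Phi|\le C\omega_0[\Phi],\qquad|(\mathcal A_B-\mathcal A)\Phi|\le C\eta\,\omega_1[\Phi].
$$

*(b) For every kernel $\tilde B\le B^{sh}$,*
$$
|\mathcal A\Phi|\le\frac{C}{sr}[\Phi]_s,\qquad|\mathcal A_{\tilde B}\Phi|\le\frac Cs\,\omega_0[\Phi]_s,\qquad|(\mathcal A_{B^{sh}}-\mathcal A)\Phi|\le\frac{C\eta}{s^3}\,\omega_1[\Phi]_s .
$$

*(c) We have $\|\nu\|_\infty\le Cs^{-4}\eta^{3/8}$.*

*(d) The bilinear maps $Q$ and $\eta^{-1}(Q_B-Q)$ are continuous from $\mathcal S\times\mathcal S$ to $\mathcal S$, uniformly in $B$. Their values have zero mass, momentum and energy.*

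*Proof.* The circle averages satisfy $\partial_y\big(y(1-y)\partial_yS_y\Phi\big)=S_y\Delta_\sigma\Phi$, so
$$
y(1-y)\,\partial_yS_y\Phi=\int_0^yS_{y'}\Delta_\sigma\Phi\,dy'=-\int_y^1S_{y'}\Delta_\sigma\Phi\,dy' .
$$
We use the first integral for $y\le\frac12$ and the second for $y>\frac12$. This gives the first inequality below. Applying it to $\Delta_\sigma\Phi$ inside the first integral gives the second one:
$$
|S_y\Phi-\Phi|\le2y\sup|\Delta_\sigma\Phi|,\qquad
|S_y\Phi-\Phi-y\Delta_\sigma\Phi|\le Cy^2\sup\big(|\Delta_\sigma\Phi|+|\Delta_\sigma^2\Phi|\big).\tag{3.1}
$$
The suprema are over the points of the collision sphere with $|v'-v|\le2r\sqrt y$. For $y>\frac12$ this is the whole sphere.

Now use the coordinates $(v+v_*)/2$ and $z$. The function $\Delta_\sigma^j\Phi$ is a sum of terms $P_\alpha(z)\partial_z^\alpha\Phi$, with $1\le|\alpha|\le2j$ and $P_\alpha$ homogeneous of degree $|\alpha|$. Suppose that $|\nabla^i\Phi|\le\Theta$ for $1\le i\le4$ within distance $s$ of $(v,v_*)$. Then
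$$
|\Delta_\sigma\Phi|\le Cs^{-1}r^2\Theta,\qquad|\Delta^2_\sigma\Phi|\le Cs^{-1}r^2\langle r\rangle^2\Theta .\tag{3.2}
$$
Only the terms with $|\alpha|=1$ need an argument. If $r\ge s$, use $r\le r^2/s$. If $r<s$, symmetry gives $\nabla_z\Phi=0$ at $z=0$, and hence $|\nabla_z\Phi|\le Cr\Theta$.

Parts (a) and (b) follow by integrating (3.1) against the kernel and using (3.2). For the last bound in (b), note that replacing $B$ by $B^{sh}$ changes $m_1$ by at most $(r/s)^2m_2$.

For (c), we have $\nu\le4r^{-3}(r/s)^{2j}m_j$ for $j=1,2$. If $r\le1$, this gives $\nu\le C\eta s^{-4}$. If $r\ge1$, it gives $\nu\le Cs^{-4}\min(\eta r^{5/4},r^{-3/4})\le Cs^{-4}\eta^{3/8}$.

For (d), the quantity $|v|^2+|v_*|^2$ is constant on collision spheres. Therefore $[u\odot w]$ decays faster than any power, and (a), (b) give weighted sup bounds. The operators commute with translations, so Leibniz's rule gives the same bounds for the derivatives. Finally, $\mathcal A_B\Phi$ and $\mathcal A\Phi$ are symmetric and have mean zero on each collision sphere. This gives the conservation laws. $\square$

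### 3.2 Entropy inequalities

Let $\delta,L>0$ and $p(v)=e^{-|v|^2/L^2}$. We call $g=\delta p\,e^{\phi}$ a *reference density* if $\phi$ is a test function as in **Definition 2.1**. It need not have mass one. For a probability density $F$ put
$$
h=F/g,\qquad\psi(x)=x\log x-x+1,\qquad H(F|g)=\int g\,\psi(h)\ge0 ,
$$
and write $\mathbf G=g\otimes g$, $\mathbf h=h\otimes h$.

The function $p\otimes p$ is constant on collision spheres. Therefore $\log(\mathbf G'/\mathbf G)=\mathrm D\phi$, which is bounded. By **Lemma 3.1** (a), for every kernel $\tilde B\le B$ we have $|\mathcal A_{\tilde B}\mathbf G|\le C_g\,\omega_0\mathbf G$, so that $Q_{\tilde B}(g,g)/g$ is bounded. If $D(F)<\infty$, we may thus define
$$
I(\tilde B)=-\frac14\int\tilde B\,(\mathbf F'-\mathbf F)\log\frac{\mathbf h'}{\mathbf h}-\int(h-1)\,Q_{\tilde B}(g,g)\,dv .
$$
Both integrals converge absolutely, and $I$ is additive in $\tilde B$.

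For an H-solution we set
$$
\mathcal H(t)=H(f_0)-\int_0^tD(F_\tau)\,d\tau-\int F_t\phi_t-\log\delta+\frac3{L^2}-1+\int g_t .\tag{3.3}
$$
The entropy and energy inequalities give $H(F_t|g_t)\le\mathcal H(t)$, with equality at $t=0$. By (2.1), $\mathcal H$ is absolutely continuous, and for almost every $t$,
$$
\mathcal H'=I(B)+\int(h-1)\,R\,dv,\qquad R:=Q_B(g,g)-\partial_tg .\tag{3.4}
$$

We shall divide the collisions into three classes and use a different bound for each.

**Lemma 3.2.** *Assume that $D(F)$ and $H(F|g)$ are finite, and let $\tilde B\le B$ be a kernel.*

*(i) In all cases,*
$$
I(\tilde B)\le\frac12\int\tilde B\,\mathbf F\,|\mathrm D\phi|^2+\Big\|\frac{Q_{\tilde B}(g,g)}g\Big\|_\infty\|F-g\|_{L^1}.
$$

*(ii) If $\tilde B$ vanishes for small $r$, then*
$$
I(\tilde B)\le\frac12\iint\frac{\mathcal A_{\tilde B}\mathbf G}{\mathbf G}\,(F-g)(v)\,(F-g)(v_*)\,dv\,dv_* .
$$

*(iii) If $\int_{S^2}\tilde B\,d\sigma\le\bar\nu$ for all $r$, then $I(\tilde B)\le\bar\nu\,H(F|g)$.*

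*Proof.* (i) The quantity $-(\mathbf F'-\mathbf F)\big(\log(\mathbf F'/\mathbf F)-\mathrm D\phi\big)$ is positive only if $\log(\mathbf F'/\mathbf F)$ lies between $0$ and $\mathrm D\phi$. In that case it is at most $(\mathbf F+\mathbf F')|\mathrm D\phi|^2$. Now integrate and symmetrize.

(ii) From $\log x\le x-1$ we get
$$
-(\mathbf F'-\mathbf F)\log\frac{\mathbf h'}{\mathbf h}=\mathbf F\log\frac{\mathbf h'}{\mathbf h}+\mathbf F'\log\frac{\mathbf h}{\mathbf h'}\le-(\mathbf G'-\mathbf G)(\mathbf h'-\mathbf h).\tag{3.5}
$$
Suppose first that $\tilde B$ also vanishes for $y<1/N$. Its total rate is then bounded, and we may symmetrize. This shows that the first term of $I(\tilde B)$ is at most $\frac12\iint hh_*\,\mathcal A_{\tilde B}\mathbf G$. The bound passes to the limit $N\to\infty$ by dominated convergence, since $\omega_0$ is bounded away from $r=0$.

The second term of $I(\tilde B)$ equals $-\frac12\iint(h+h_*-2)\,\mathcal A_{\tilde B}\mathbf G$. Since $\iint\mathcal A_{\tilde B}\mathbf G=0$, the sum is $\frac12\iint(h-1)(h_*-1)\,\mathcal A_{\tilde B}\mathbf G$.

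(iii) Use $\mathbf h\log x\le x+\mathbf h\log\mathbf h-\mathbf h$ with $x=h'$ and with $x=h'_*$. This gives
$$
\mathbf F\log\frac{\mathbf h'}{\mathbf h}\le\mathbf G\big(h'+h_*'+\mathbf h\log\mathbf h-2\mathbf h\big)=\mathbf G\,\big(\mathrm Dh+h_*\psi(h)+h\,\psi(h_*)\big).
$$
Insert this bound and its primed version in the equality in (3.5). The term $\frac12\int\tilde B\,\mathbf G\,\mathrm Dh$ equals $\int(h-1)Q_{\tilde B}(g,g)$ and cancels. What remains is $\int\tilde B\,F_*\,g\,\psi(h)\le\bar\nu H(F|g)$. $\square$

## 4 Relative entropy and the Boltzmann equation

In Sections 4.1–4.3 we fix $n$ and put
$$
K=10(n+1),\qquad\delta=\eta^K,\qquad L=\eta^{-1/1000},\qquad s=L^{-3},\qquad\kappa=\frac1{500K}.
$$
Thus $\delta^\kappa=L^{-2}$. The number $L$ serves both as a velocity cutoff and as a time horizon. Constants $C,c$ depend only on $f_0$ and $n$.

We may assume that $\eta$ is smaller than such a constant, since otherwise **Theorem 2.2** follows from **Lemma 2.1** (c). By **Lemma 3.1** (c) we then have $\|\nu\|_\infty\le\eta^{1/3}$.

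### 4.1 Positivity and gradient estimate for the approximate solution

Let $\chi$ be smooth and compactly supported in the open unit ball, with $0\le\chi\le1$ and $\chi=1$ for $|v|\le\frac12$. Put
$$
\tilde f=\sum_{j=0}^{2K}w_j,\qquad u=\chi(v/L)\,\tilde f,\qquad E_0=\partial_tu-Q_B(u,u).
$$
By **Lemma 2.1** and **Lemma 3.1** (d), in every Schwartz norm and uniformly in $t\ge0$,
$$
u=O(1),\qquad u-f=O(\eta),\qquad u-\tilde f=O(\delta^2),\qquad E_0=O(\delta^2).\tag{4.1}
$$
Collisions conserve energy, so $E_0=0$ for $|v|>2L$.

Let $A=A[u]$. By (4.1) and the ellipticity bound (5.1),
$$
A\ge c\langle v\rangle^{-3}I,\qquad|\nabla A|\le C\langle v\rangle^{-2}\qquad\text{for }|v|\le L .\tag{4.2}
$$

**Lemma 4.1.** *Let $q=u+\delta$. On $[0,L]\times\mathbb R^3$ we have $u\ge-\delta/4$ and*
$$
|\nabla^ju|\le Cq^{1-j\kappa}\le CL^{2j}q,\qquad0\le j\le5 .\tag{4.3}
$$

*Proof.* Put $W=q^\kappa$. At time $0$ we have $u=\chi(v/L)f_0\ge0$ and $|\nabla W|\le C$. The gradient bound follows from **Hypothesis 2.2** for $|v|\le L/2$, and from $|\nabla u|\le C\delta^2$ elsewhere.

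Let $\Gamma\ge1$ be a constant larger than this initial bound, to be fixed in Step 4. Let $t_*>0$ be the largest time in $[0,L]$ such that
$$
u\ge-\delta/4\quad\text{and}\quad|\nabla W|\le\Gamma\qquad\text{on }[0,t_*]\times\mathbb R^3 .\tag{4.4}
$$
We show that (4.4) implies (4.3), and that both inequalities in (4.4) are strict at $t_*$. Since $u$ has compact support, this forces $t_*=L$. Constants which depend on $\Gamma$ are written $C_\Gamma$, and $\eta$ is taken small after $\Gamma$ is chosen.

**Step 1 (higher derivatives).** By (4.4), $|u|\le q$. On the ball of radius $\rho=W(v)/\Gamma$ around $v$ we have $q\le2^{1/\kappa}q(v)$. The interpolation inequality on this ball, with the integer $N=1/\kappa$, gives
$$
\rho^j|\nabla^jq(v)|\le C\big(q(v)+\rho^N\|\nabla^Nu\|_\infty\big)\le Cq(v).
$$
This is (4.3) on $[0,t_*]$, with constant $C_\Gamma$. In particular $|\nabla\log q|\le C_\Gamma L^2$, so $q$ changes by a bounded factor over distances of order $s$.

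**Step 2 (the equation for $q$).** We write
$$
\partial_tq=A:\nabla^2q+8\pi u^2+P+E,\tag{4.5}
$$
where
$$
P=\iint B^{lg}\,u'u_*'\,d\sigma\,dv_*,\qquad E=(Q_{B^{sh}}-Q)(u,u)-u\,(\nu*u)+E_0 .
$$

For $\Phi=u\otimes u$ and for $\Phi=u\odot\partial_iu$, Step 1 gives $[\Phi]_s\le C_\Gamma L^{10}\,q\otimes q$. Only pairs with $|v|^2+|v_*|^2\le2L^2$ contribute. By **Lemma 3.1** (b), the first term of $E$ and its gradient are bounded by $C_\Gamma\eta L^{24}q$. For the other two terms we use $\|\nu\|_\infty\le\eta^{1/3}$ and (4.1). Altogether,
$$
|E|+|\nabla E|\le\eta^{1/4}q .\tag{4.6}
$$

The gain term $P$ need not be small compared with $q$, but it is almost nonnegative. Let
$$
P^+=\iint_{|v_*|\le2L}B^{lg}\,q'q_*'\,d\sigma\,dv_*\ge0 .
$$
The measure $B^{lg}1_{\{|v_*|\le2L\}}\,d\sigma\,dv_*$ has mass at most $CL^3\eta^{1/3}\le\eta^{1/4}$. By translation invariance, $\nabla P$ is the integral of $(\nabla u)'u'_*+u'(\nabla u)'_*$, which is bounded by $C_\Gamma(q'q_*')^{1-\kappa}$. Using $|u'u'_*-q'q'_*|\le C\delta$ and Hölder's inequality, we get
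$$
P\ge P^+-C\eta^{1/4}q,\qquad|\nabla P|\le C_\Gamma\,\eta^{\kappa/4}(P^+)^{1-\kappa}.\tag{4.7}
$$

**Step 3 (lower bound).** At a negative minimum of $u(t,\cdot)$ we have $|v|<L$, $A:\nabla^2u\ge0$ and $q\le\delta$. So (4.5)–(4.7) give $\partial_tu\ge-C\eta^{1/4}\delta$ at that point. It follows that $u\ge-C\eta^{1/4}L\delta>-\delta/4$ on $[0,t_*]$.

**Step 4 (gradient bound).** With $\mu=1/\kappa-1$, equation (4.5) becomes
$$
\partial_tW=A:\nabla^2W+\mu\,\frac{A\nabla W\cdot\nabla W}W+U,\qquad U=\kappa q^{\kappa-1}(8\pi u^2+P+E).
$$
Suppose that $\nabla W(t_*,v)=\Gamma\xi$ for some $v$ and some unit vector $\xi$. Then $|v|<L$, and $|\nabla W|^2$ attains its maximum over $[0,t_*]\times\mathbb R^3$ at this point. Hence $\nabla^2W\xi=0$ and $(\partial_t-A:\nabla^2)|\nabla W|^2\ge0$ there. Differentiating the equation gives
$$
0\le-\sum_iA\nabla\partial_iW\cdot\nabla\partial_iW+\Gamma\,\partial_\xi A:\nabla^2W
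+\mu\Big(\Gamma^3\,\frac{\partial_\xi A\,\xi\cdot\xi}W-\Gamma^4\,\frac{A\xi\cdot\xi}{W^2}\Big)+\Gamma\,\partial_\xi U .
$$
By (4.2) and Young's inequality, the terms other than the last add up to at most $C\Gamma^2-c\,\Gamma^4\langle v\rangle^{-3}W^{-2}$. Moreover $W^2\le C\langle v\rangle^{-3}$ for $|v|\le L$, because $u$ is bounded in $\mathcal S$ and $\delta^{2\kappa}=L^{-4}$.

For the last term we use $\kappa q^{\kappa-1}\partial_\xi q=\Gamma$. With $X=P^+/q\ge0$, the bounds (4.6) and (4.7) give
$$
\begin{aligned}
\partial_\xi U&=8\pi\Gamma\Big(2u-(1-\kappa)\frac{u^2}q\Big)+\kappa q^{\kappa-1}\partial_\xi(P+E)-(1-\kappa)\Gamma\,\frac{P+E}q\\
&\le C\Gamma+C_\Gamma\,\eta^{\kappa/4}X^{1-\kappa}-\tfrac12\Gamma X .
\end{aligned}
$$
Since $X^{1-\kappa}\le1+X$, this is at most $C\Gamma$ for small $\eta$.

We have obtained $0\le C\Gamma^2-c\Gamma^4$, with $C$ and $c$ independent of $\Gamma$ and $\eta$. This is false if $\Gamma$ is large enough. $\square$

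### 4.2 The reference density

On $[0,L]$ we define
$$
g=u+\delta p,\qquad p=e^{-|v|^2/L^2},\qquad\phi=\log\Big(1+\frac u{\delta p}\Big).
$$
On the support of $u$ we have $p\ge1/e>1/4$. By **Lemma 4.1**, $g$ is a reference density, $g\ge c\,\delta p$, and $g/p$ is comparable to $q$. For $1\le j\le4$,
$$
|\nabla^j(g/p)|\le CL^{2j}\,g/p,\qquad|\nabla^jg|\le Cg^{1-j\kappa},\qquad|\nabla^2\phi|\le CL^4,\qquad|\phi|\le C\log\frac1\delta .\tag{4.8}
$$
For the second bound we also used $|\nabla^jp|\le Cp^{1-\kappa}$. Finally, $\|g\|_\infty$, $\int g^{1/8}$ and $\int\langle v\rangle^6g$ are bounded by $C$.

**Lemma 4.2.** *Let $0\le t\le L$. For every kernel $\tilde B\le B^{sh}$,*
$$
|\mathcal A_{\tilde B}\mathbf G|\le CL^{11}\omega_0\,\mathbf G .\tag{4.9}
$$
*Moreover,*
$$
\iint\frac{|\mathcal A_{B^{sh}}\mathbf G|^2}{\mathbf G}\,dv\,dv_*\le C(1+t)^{-4},\tag{4.10}
$$
*and the function $R$ in (3.4) satisfies*
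$$
|R|\le CL^{-2}g,\qquad\|R\|_{L^1}\le C\delta L^6 .\tag{4.11}
$$

*Proof.* Let $\Phi=(g/p)\otimes(g/p)$. By (4.8), $[\Phi]_s\le CL^8\Phi$. The factor $p\otimes p$ commutes with $\mathcal A$ and $\mathcal A_{\tilde B}$. So **Lemma 3.1** (b) gives (4.9), and also
$$
|(\mathcal A_{B^{sh}}-\mathcal A)\mathbf G|\le C\eta L^{17}\omega_1\mathbf G .
$$
We have $\iint\omega_1^2\,\mathbf G\le C$ and $\eta L^{17}\le C(1+t)^{-2}$. It is therefore enough to prove (4.10) with $\mathcal A$ in place of $\mathcal A_{B^{sh}}$.

By (4.8), $|\nabla^j\mathbf G|\le C\mathbf G^{1-j\kappa}$. In particular $\mathbf G^\kappa$ is Lipschitz. Apply the first bound of **Lemma 3.1** (b) at the scale $c\,\mathbf G(v,v_*)^\kappa$. We get
$$
|\mathcal A\mathbf G|\le Cr^{-1}\mathbf G^{1-5\kappa}\le Cr^{-1}\mathbf G^{3/4}.
$$
On the other hand, $\mathcal A(M\otimes M)=0$, and $\|g_t-M\|_{C^4}\le C(1+t)^{-8}$ for $t\le L$. The same bound at scale one gives $|\mathcal A\mathbf G|\le Cr^{-1}(1+t)^{-8}$. Raise these two estimates to the powers $3/2$ and $1/2$ and multiply them:
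$$
|\mathcal A\mathbf G|^2/\mathbf G\le C(1+t)^{-4}r^{-2}\mathbf G^{1/8}.
$$
Integration gives (4.10).

Since $Q_B(p,p)=0$, we have $R=2\delta\,Q_B(u,p)-E_0$. The term $E_0$ satisfies (4.11), by (4.1) and its support. The function $\zeta=u/p$ has bounded derivatives, and
$$
2Q_B(u,p)=p\int p_*\,\mathcal A_B(\zeta+\zeta_*)\,dv_* .
$$
By **Lemma 3.1** (a), $|Q_B(u,p)|\le Cp\int p_*\,\omega_0(r)\,dv_*\le CL^3p$. This proves the $L^1$ bound. For $|v|\ge L^8$ the integral is at most $CL^3|v|^{-3/4}\le CL^{-3}$, which proves the pointwise bound in that region.

For $|v|\le L^8$, **Lemma 3.1** (a) gives $|(Q_B-Q)(u,p)|\le C\eta L^{27}p$. It remains to consider
$$
2\delta\,Q(u,p)=\delta A[u]:\nabla^2p+\delta A[p]:\nabla^2u+16\pi\delta\,up .
$$
The last two terms are bounded by $C\delta L^6g$, by (4.3) and $|A[p]|\le CL^2$. Since $a(v-v_*)v\cdot v=a(v-v_*)v_*\cdot v_*$, we have $|A[u]v\cdot v|\le C$. The first term is thus bounded by $CL^{-2}\delta p\le CL^{-2}g$. $\square$

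### 4.3 Proof of the main result (Theorem 2.2)

**Step 1 (initial value).** For $|v|\le L/2$ we have $f_0\le g_0$. Elsewhere, $f_0\log(f_0/g_0)\le f_0\,(C+\log(1/\delta)+|v|^2)$, and $f_0$ decays rapidly. Since $g_0-f_0\le\delta p$ everywhere,
$$
\mathcal H(0)=H(f_0|g_0)\le C\delta L^3 .
$$

**Step 2 (differential inequality).** Consider a time $t\le L$ at which (3.4) holds, $D(F_t)<\infty$ and $\mathcal H(t)\le\delta^{1/2}$. Write $F-g=d_1+d_2$, with $d_1=(F-g)1_{\{h\le2\}}$. We have $\psi(h)\ge c(h-1)^2$ for $h\le2$ and $\psi(h)\ge c(h-1)$ for $h>2$. Therefore
$$
\int\frac{d_1^2}g\le C\mathcal H,\qquad\|d_2\|_{L^1}\le C\mathcal H,\qquad\|F-g\|_{L^1}\le C\delta^{1/4},\qquad F\le2g+d_2 .\tag{4.12}
$$
Let $r_0=\delta^{1/3}<s$. We decompose
$$
B=B^0+B^1+B^{lg},\qquad B^0=B\,1_{\{r\le r_0\}},\qquad B^1=B^{sh}1_{\{r>r_0\}} .
$$

For $B^0$ we use **Lemma 3.2** (i). By (4.12), $\iint_{r\le r_0}\mathbf F\le C(r_0^3+\mathcal H^2)\le C\delta$. By (4.9), $|Q_{B^0}(g,g)|\le CL^{11}r_0^{7/4}g$. With (2.2) and (4.8), this gives
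$$
I(B^0)\le CL^8r_0^{3/4}\,\delta+CL^{11}r_0^{7/4}\delta^{1/4}\le C\delta^{3/4}.
$$

For $B^1$ we use **Lemma 3.2** (ii). Put $\Psi=\mathcal A_{B^1}\mathbf G/\mathbf G$. By (4.9) and (4.10),
$$
\|\Psi\|_{L^2(g\otimes g)}\le C(1+t)^{-2},\qquad\sup_v\|\Psi(v,\cdot)\|_{L^2(g)}\le CL^{11},\qquad\|\Psi\|_\infty\le CL^{11}r_0^{-5/4}.
$$
We apply these bounds to $d_1\otimes d_1$, to the two mixed products, and to $d_2\otimes d_2$, respectively:
$$
I(B^1)\le C\Big((1+t)^{-2}\mathcal H+L^{11}\mathcal H^{3/2}+L^{11}\delta^{-5/12}\mathcal H^2\Big)\le C\big((1+t)^{-2}+L^{-1}\big)\mathcal H .
$$

For $B^{lg}$, **Lemma 3.2** (iii) gives $I(B^{lg})\le\eta^{1/3}\mathcal H$.

Finally, (4.11) gives
$$
\int|h-1|\,|R|\le\|R\|_{L^1}+CL^{-2}\|d_2\|_{L^1}\le C\delta^{3/4}+CL^{-2}\mathcal H .
$$
Inserting these four estimates in (3.4), we obtain
$$
\mathcal H'\le C\big((1+t)^{-2}+L^{-1}\big)\mathcal H+C\delta^{3/4}.
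$$

**Step 3 (times $t\le L$).** The coefficient of $\mathcal H$ has integral at most $C$ on $[0,L]$. By Gronwall's lemma, $\mathcal H\le CL\delta^{3/4}$ as long as $\mathcal H\le\delta^{1/2}$. Since $CL\delta^{3/4}<\delta^{1/2}$, continuity shows that $\mathcal H\le\delta^{1/2}$ on all of $[0,L]$. By (4.12) and (4.1),
$$
\sup_{t\le L}\|F_t-\tilde f_t\|_{L^1}\le C\delta^{1/4}.\tag{4.13}
$$

**Step 4 (times $t\ge L$).** By **Lemma 2.1**, $\|\tilde f_t-M\|_{L^1}\le C\delta$ for $t\ge L$. In particular $\|F_L-M\|_{L^1}\le C\delta^{1/4}$. For $t\ge L$, the entropy inequality and (3.3) give
$$
\begin{aligned}
H(F_t)&\le H(f_0)-\int_0^LD(F_\tau)\,d\tau\\
&=\mathcal H(L)+\int(F_L-M)\phi_L+H(M)-H(M|g_L)\\
&\le H(M)+C\delta^{1/5}.
\end{aligned}
$$
Since $\int|v|^2F_t\le3$, it follows that $H(F_t|M)\le C\delta^{1/5}$. Pinsker's inequality gives $\|F_t-M\|_{L^1}\le C\delta^{1/10}$.

Together with (4.13), this proves
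$$
\sup_{t\ge0}\|F_t-\tilde f_t\|_{L^1}\le C\delta^{1/10}=C\eta^{n+1}.
$$
By **Lemma 2.1** (c), the terms $w_{n+1},\dots,w_{2K}$ of $\tilde f$ are $O(\eta^{n+1})$ in $L^1$, uniformly in time. The theorem follows. $\square$

### 4.4 Proof of Theorem 2.3

Let $\hat B(r,y)=(B(r,y)+B(r,1-y))1_{\{y\le1/2\}}$, and define the nonsymmetric form
$$
\mathcal Q(u,w)=\iint\hat B\,(u_*'w'-u_*w)\,d\sigma\,dv_* .
$$
Then $\mathcal Q(F,F)=Q_B(F,F)$. The function $\beta=r^3\hat B$ is nondecreasing in $r$, and $\pi\int y\beta(r,y)\,dy\le m_1(r)$.

**Step 1 (a bilinear estimate).** We show that, for $w$ in a bounded subset of $\mathcal S$,
$$
\|\mathcal Q(u,w)\|_{L^1}\le C\|u\|_{L^1}.\tag{4.14}
$$
By duality, it is enough to bound
$$
J=\iint\hat B\,w(v)\,\big(\varphi(v')-\varphi(v)\big)\,d\sigma\,dv
$$
by $C\|\varphi\|_\infty$, uniformly in $v_*$. We take $v_*$ as the origin.

Fix $y\le\frac12$ and put $\varrho=\sqrt{1-y}$. We have $|v'|=\varrho|v|$ and $v-v'\perp v'$. We take $z=v'$ as the new variable in the gain term. By rotation invariance, $dv$ becomes $\varrho^{-3}dz$, and $v=z+\zeta$, where $\zeta$ is uniform on the circle of radius $|z|\sqrt y/\varrho$ in $z^\perp$. With $r=|z|$, we find $J=\int\varphi\,(T+\Xi\,w)\,dz$, where
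$$
T(z)=\frac{4\pi}{r^3}\int_0^{1/2}\beta(r/\varrho,y)\,\mathbb E\big[w(z+\zeta)-w(z)\big]\,dy,
$$
$$
\Xi(r)=\frac{4\pi}{r^3}\int_0^{1/2}\big(\beta(r/\varrho,y)-\beta(r,y)\big)\,dy\ \ge0 .
$$

Since $\zeta$ is centered,
$$
\big|\mathbb E[w(z+\zeta)-w(z)]\big|\le2r^2y\int_0^1\mathbb E|\nabla^2w(z+\tau\zeta)|\,d\tau .
$$
For fixed $y$ and $\tau$, the variable $\xi=z+\tau\zeta$ has a constant ratio $|\xi|/|z|\in[1,\sqrt2]$. We change to this variable and use the monotonicity of $\beta$:
$$
\|T\|_{L^1}\le C\int\frac{m_1(2|\xi|)}{|\xi|}\,|\nabla^2w(\xi)|\,d\xi\le C\big(\|\nabla^2w\|_{L^1}+\|\nabla^2w\|_\infty\big).
$$

For $R>0$ we have
$$
\int_0^R\Xi(r)\,r^2dr=4\pi\int_0^{1/2}\int_R^{R/\varrho}\beta(r,y)\,\frac{dr}r\,dy\le C\,m_1(2R).
$$
The average of $|w|$ over any sphere of radius $r$ is at most $C\min(1,r^{-2})$. Summing over dyadic shells gives $\int\Xi|w|\le C\sum_{j\ge0}4^{-j}m_1(2^{j+1})\le C$. This proves (4.14).

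**Step 2 (comparison).** Let $d=f-F$. Along almost every characteristic,
$$
(\partial_t+v\cdot\nabla_x)\,d_+=1_{\{d>0\}}\Big(\mathcal Q(F,d)+\mathcal Q(d,f)+(Q-Q_B)(f,f)\Big).
$$
Since $F\ge0$, we have $1_{\{d>0\}}\mathcal Q(F,d)\le\mathcal Q(F,d_+)$. Since $0\le d_+\le f$, the gain and loss parts of $\mathcal Q(F,d_+)$ are integrable in $(t,x,v)$, and their integrals are equal. We integrate, using (4.14) and **Lemma 3.1** (d) at each $(t,x)$:
$$
\|d_+(t)\|_{L^1}\le\|d(0)\|_{L^1}+C\int_0^t\big(\|d(\tau)\|_{L^1}+\eta\big)\,d\tau .
$$
Conservation of mass gives $\|d(t)\|_{L^1}\le2\|d_+(t)\|_{L^1}+\|d(0)\|_{L^1}$. Gronwall's lemma completes the proof. $\square$

## 5 Appendix

### 5.1 Known results on the Landau equation

We use the following facts, for a nonnegative normalized datum $f_0\in\mathcal S$.

1. Equation (1.2) has a unique global solution $f\in C^1([0,\infty);\mathcal S)$, and its Fisher information $\int|\nabla f|^2/f$ is finite and nonincreasing. See [15, Theorems 1.1 and 1.2, Remark 1.3 and Section 2], and [17, 19] for the local theory.

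2. Every moment of $f_t$ grows at most linearly in time, and $H(f_t|M)\le C_n(1+t)^{-n}$ for every $n$. See Theorem 2 and the moment estimates of [5].

3. The bounds on mass, energy and entropy imply (see [22])
$$
A[f_t](v)\ge c\langle v\rangle^{-3}I\qquad\text{for all }t\ge0 .\tag{5.1}
$$

4. Let $\mathcal L=2Q(M,\cdot)$. By the semigroup estimates of [6], for every $n$ there is $l$ such that
$$
\|e^{t\mathcal L}u\|_{0,4}\le C(1+t)^{-n}\|u\|_{0,l}\tag{5.2}
$$
whenever $u$ has zero mass, momentum and energy.

We also use the interpolation inequality
$$
\|u\|_{k,l}^2\le C\|u\|_{0,0}\|u\|_{2k,2l}.\tag{5.3}
$$

### 5.2 Proof of Lemma 2.1

**(a)** The Fisher information bound and Sobolev's inequality give $\|f_t\|_{L^3}\le C$. By Hölder's inequality,
$$
\|f-M\|_{0,l}\le\|f-M\|_{L^1}^{1/8}\,\|\langle v\rangle^{8l}(f+M)\|_{L^1}^{1/8}\,\|f-M\|_{L^3}^{3/4}.
$$
By the second fact above, the right side decays faster than any power of $t$. In view of (5.3), it remains to prove for all $k$ the statement
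$$
\sup_{t\ge0}\Big(\|f_t\|_{k,l}^2+\int_t^{t+1}\|f_\tau\|_{k+1,l}^2\,d\tau\Big)<\infty\qquad\text{for all }l .\tag{5.4}
$$

Write (1.2) as $\partial_tf=\nabla\cdot\big(A[f]\nabla f-f\operatorname{div}A[f]\big)$. The matrix $A[f]$ is bounded and satisfies (5.1). For $l\ge2$, the weighted energy estimate reads
$$
\frac d{dt}\|f\|_{k,l}^2+c\|f\|_{k+1,l-3/2}^2\le C\|f\|_{k,l}^2+C\sum_{\substack{j\ge1\\ i+j\le k+1}}\big\|\langle v\rangle^{l+2}\,|\nabla^jA[f]|\,|\nabla^if|\big\|_{L^2}^2 .
$$
Since $|\nabla a|\le C|z|^{-2}$, the Hardy–Littlewood–Sobolev inequality gives $\|\nabla^jA[f]\|_{L^6}\le C\|f\|_{j-1,0}$. Hölder's and Sobolev's inequalities give $\|\langle v\rangle^{l+2}\nabla^if\|_{L^3}^2\le C\|f\|_{i+1,0}\|f\|_{i,2l+4}$. Each term of the sum is thus at most
$$
C\,\|f\|_{j-1,0}^2\,\|f\|_{i+1,0}\,\|f\|_{i,2l+4}.
$$

The terms with $j=1$ are absorbed by the left side, at the cost of $C\|f\|_{k,2l+4}^2$. For $k=0$ there are no other terms, and (5.4) follows.

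Let $k\ge1$ and assume (5.4) for $k-1$. A term with $j\ge2$ has $i\le k-1$, so it is at most $C\|f\|_{k,0}^3$. Hence
$$
\frac d{dt}\|f\|_{k,l}^2+c\|f\|^2_{k+1,l-3/2}\le C\big(1+\|f\|^2_{k,2l+4}\big)\big(1+\|f\|_{k,l}^2\big).
$$
Both factors on the right have uniformly bounded integrals over unit time intervals. The uniform Gronwall lemma gives (5.4) for $k$.

**(b)** The equation is
$$
\partial_tu=A[f]:\nabla^2u+A[u]:\nabla^2f+16\pi fu+\Sigma .
$$
By (a), $|A[f]|\le C\langle v\rangle^{-1}$, and $|\nabla^jA[f]|\le C_j\langle v\rangle^{-2}$ for $j\ge1$. Also $\|\nabla^jA[u]\|_\infty\le C\|u\|_{j,2}$. In the weighted energy estimate, the terms with $k+1$ derivatives of $u$, other than the dissipation, therefore carry a weight at most $C\langle v\rangle^{2l-2}$. By (5.1) and Young's inequality, for $l\ge3$,
$$
\frac d{dt}\|u\|_{k,l}^2+c\|u\|_{k+1,l-3/2}^2\le C\|u\|_{k,l-1/2}^2+C\|\Sigma\|_{k,l+1/2}^2 .\tag{5.5}
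$$
These estimates persist when a small multiple of $\Delta u$ is added to the equation. They give existence and uniqueness in $C^1([0,\infty);\mathcal S)$ by the usual vanishing viscosity argument.

Let $Y(t)=\sup_{\tau\le t}\|u_\tau\|_{0,4}$. We write $|\Sigma|$ for a continuous seminorm on $\mathcal Z$, which may change from line to line. We claim that
$$
\|u_t\|_{k,l}\le C(1+t)^{C}\big(Y(t)+|\Sigma|\big),\tag{5.6}
$$
with constants depending on $k$ and $l$. For $k=0$ this follows from (5.5), by increasing $l$ in steps of $1/2$. For $k\ge1$, interpolation on unit balls gives
$$
\|u\|_{k,l-1/2}^2\le\epsilon\|u\|_{k+1,l-3/2}^2+C_\epsilon\|u\|_{0,l+k}^2 .
$$
Inserting this in (5.5) reduces the claim to the case $k=0$.

By Duhamel's formula,
$$
u_t=\int_0^te^{(t-\tau)\mathcal L}\big(2Q(f_\tau-M,u_\tau)+\Sigma_\tau\big)\,d\tau .
$$
The function in parentheses has zero mass, momentum and energy. The rapid decay of $f-M$ absorbs the polynomial factor in (5.6). So (5.2) gives, for every $n$,
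$$
\|u_t\|_{0,4}\le C\int_0^t(1+t-\tau)^{-n}(1+\tau)^{-n}\big(Y(\tau)+|\Sigma|\big)\,d\tau .
$$
With $n=2$, Gronwall's lemma gives $Y\le C|\Sigma|$. Substituting this back, we get $\|u_t\|_{0,4}\le C(1+t)^{-n}|\Sigma|$ for every $n$. Together with (5.3) and (5.6), this bounds every seminorm of $u$ in $\mathcal Z$.

**(c)** Since $Q_B(M,M)=Q(M,M)=0$, the source in (2.3) for $j=1$ equals $(Q_B-Q)(f-M,f+M)$. By (a) and **Lemma 3.1** (d), it is $O(\eta)$ in $\mathcal Z_0$.

For $j\ge2$, each source term contains a factor $w_i$ with $i\ge1$. By induction, the source is $O(\eta^j)$ in $\mathcal Z_0$. Part (b) gives $w_j=O(\eta^j)$ in $\mathcal Z$.

Summing (1.2) and (2.3) for $1\le j\le J$, we find
$$
Q_B(\tilde f,\tilde f)-\partial_t\tilde f=\sum_{\substack{i,k\le J\\ i+k>J}}Q(w_i,w_k)+\sum_{\substack{i,k\le J\\ i+k\ge J}}(Q_B-Q)(w_i,w_k)=O(\eta^{J+1}).\qquad\square
$$

## References

[1] R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, *Arch. Ration. Mech. Anal.* 152 (2000).

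[2] R. Alexandre, C. Villani, On the Landau approximation in plasma physics, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 21 (2004).

[3] V. Bally, Y. Qin, Total variation distance between a jump-equation and its Gaussian approximation, arXiv:2212.07417.

[4] R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, *Comm. Pure Appl. Math.* 33 (1980).

[5] K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case, *Arch. Ration. Mech. Anal.* 224 (2017); arXiv:1510.08704.

[6] K. Carrapatoso, S. Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, *Ann. PDE* 3 (2017).

[7] P. Degond, B. Lucquin-Desreux, The Fokker–Planck asymptotics of the Boltzmann collision operator in the Coulomb case, *Math. Models Methods Appl. Sci.* 2 (1992).

[8] L. Desvillettes, C. Mouhot, Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions, *Arch. Ration. Mech. Anal.* 193 (2009).

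[9] R. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, *Ann. of Math.* 130 (1989).

[10] R. Duan, L. He, T. Yang, Y.-L. Zhou, Solutions to the non-cutoff Boltzmann equation in the grazing limit, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 41 (2024).

[11] X. Feng, Z. Wang, Kac's program for the Landau equation, arXiv:2506.14309.

[12] N. Fournier, D. Godinho, Asymptotic of grazing collisions and particle approximation for the Kac equation without cutoff, *Comm. Math. Phys.* 316 (2012).

[13] D. Godinho, Asymptotic of grazing collisions for the spatially homogeneous Boltzmann equation for soft and Coulomb potentials, *Stochastic Process. Appl.* 123 (2013).

[14] H. Guérin, S. Méléard, Convergence from Boltzmann to Landau processes with soft potential and particle approximations, *J. Stat. Phys.* 111 (2003).

[15] N. Guillen, L. Silvestre, The Landau equation does not blow up, *Acta Math.* 234 (2025); arXiv:2311.09420.

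[16] R. Hamilton, A matrix Harnack estimate for the heat equation, *Comm. Anal. Geom.* 1 (1993).

[17] L. He, X. Yang, Well-posedness and asymptotics of grazing collisions limit of Boltzmann equation with Coulomb interaction, *SIAM J. Math. Anal.* 46 (2014).

[18] L. He, Y.-L. Zhou, Boltzmann equation with cutoff Rutherford scattering cross section near Maxwellian, *Arch. Ration. Mech. Anal.* 242 (2021).

[19] C. Henderson, S. Snelson, A. Tarfulea, Local solutions of the Landau equation with rough, slowly decaying initial data, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 37 (2020).

[20] J. Junné, R. Winter, H. Yoldaş, A counterexample to McKean's conjecture for the Landau–Coulomb equation, arXiv:2609.03847.

[21] P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications II, *J. Math. Kyoto Univ.* 34 (1994).

[22] L. Silvestre, Upper bounds for parabolic equations and the Landau equation, *J. Differential Equations* 262 (2017).

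[23] C. Tabary, Weak-strong uniqueness for the Landau equation by a relative entropy method, preprint (2025).

[24] H. Tanaka, Probabilistic treatment of the Boltzmann equation of Maxwellian molecules, *Z. Wahrsch. Verw. Gebiete* 46 (1978).

[25] C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, *Arch. Ration. Mech. Anal.* 143 (1998).
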